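\documentclass[leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\gv}{\mathrm{gv}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[The Godbillon--Vey number and $C^r$ cobordism]
{The Godbillon--Vey number does not classify\\
$C^r$ foliations up to cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r\geq 2$ be an integer, and consider transversely oriented
codimension-one $C^r$ foliations of closed oriented $3$-manifolds.

It is shown that the Godbillon--Vey number is not a complete cobordism
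invariant of such foliations: the kernel of
$\gv:H_3(B\overline{\Gamma}{}^{\,r}_1;\Z)\to\R$ has uncountable rank.
This follows from the existence of uncountably many classes that are
independent modulo those of $C^{r+1}$ foliations.

The case $r=\infty$ is not settled.
We end with an example marking a limit of the method,
and with some questions.
\end{abstract}
\maketitle

\section{Background: From pro-nilpotent algebras to foliations}\label{S.intro}

Bergman \cite{Bergman}, adapting an argument of Serre on pro-$p$
groups, studies the span of the products in a complete algebra by
looking at expressions of one fixed finite form.
Such expressions are built from finitely many linear operators, and
a compactness property controls the set of elements they represent.
When a single form accounts for the whole span, the span is closed,
and this leads to automatic continuity of homomorphisms.
When no single form does, an infinite ``diagonal'' sum may escape
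all forms at once, and a discontinuous homomorphism
results \cite[\S6]{Bergman}.

We too shall look at expressions of fixed form, with an outcome
resembling the second, in a problem about foliations.

Throughout, {\em foliation} will mean transversely oriented
foliation of codimension one.
For $r\geq 2,$ a $C^r$ foliation of a closed oriented $3$-manifold
has a real cobordism invariant, its Godbillon--Vey number \cite{GV}.
Thurston \cite{Th72} showed in 1972 that this number takes all
real values.
A basic question since then has been whether it is the only invariant:
\begin{equation}\begin{minipage}[c]{25pc}\label{d.problem}
If a $C^r$ foliation of a closed oriented $3$-manifold has
Godbillon--Vey number zero, must it bound a $C^r$ foliation?
In homological form, is
$\gv:H_3(B\overline{\Gamma}{}^{\,r}_1;\Z)\to\R$ injective?
\end{minipage}\end{equation}
(For discussions, see \cite{Ghys}, \cite{Morita}, \cite{Ts95}.)

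The closest results I know of are the following.
Tsuboi \cite{Ts95} showed that the number vanishes exactly when the
foliation is cobordant to a limit of foliations that bound, where the
cobordisms and the limit are taken in a class of lower regularity.
In class $C^1$ there are no invariants at all \cite{Ts89}.
In the piecewise linear class, Greenberg \cite{Greenberg} found the
third homology group to be $\R\otimes_\Z\R.$
It is also known that a $C^r$ foliation need not be {\em homeomorphic}
to a $C^{r+1}$ foliation \cite{CC}, but this does not keep it
from being cobordant to one.

We shall see in Theorem~\ref{T.main} that the answer
to~(\ref{d.problem}) is negative for every finite $r\geq 2,$
and that there are $C^r$ foliations not cobordant to any
$C^{r+1}$ foliation.

Here is the plan.
For foliated circle bundles, the Godbillon--Vey number is a sum of
integrals $\int u\,dv,$ where $u$ and $v$ are logarithms of
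derivatives of diffeomorphisms (the Bott--Thurston cocycle \cite{Bott}).
We keep the formal product $u\wedge v$ instead of integrating it.
If the foliation bounds, the resulting element has a finite expression
in terms of certain obvious relations.
These expressions fall into countably many shapes, and we show
in~\S\ref{S.shapes}, by a quantitative compactness argument,
that each shape accounts for few pairs $(u,v).$
The reason is that the diffeomorphisms have one more derivative than
the functions they act on.
In~\S\ref{S.diag} we construct a family of diagonal sums too large
to be accounted for in this way.

Two ideas are borrowed.
Counting $\varepsilon$-nets to rule out finite expressions in smooth
functions is the method of Vitushkin and Kolmogorov for Hilbert's
thirteenth problem; see \cite{KT}, \cite{VH}.
And Ivanov and Mikhailov \cite{IM} have used coinvariants of an algebraic
tensor square, with a genericity argument, to show that a
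nonabelian free pro-$p$ group has uncountable discrete second homology.

\section{Review of foliated cobordism}\label{S.review}

Homology will have integer coefficients, and groups will be discrete.
For $2\leq r\leq\infty,$ write $X_r=B\overline{\Gamma}{}^{\,r}_1$ for
Haefliger's classifying space of the groupoid of germs of
orientation-preserving $C^r$ diffeomorphisms of $\R$ \cite{Haefliger}.

A $C^r$ foliation of a closed oriented $3$-manifold determines a class
in $H_3(X_r).$
This class is zero if the foliation {\em bounds}, that is, extends
over a compact oriented $4$-manifold as a $C^r$ foliation transverse
to the boundary.
The Godbillon--Vey number is a homomorphism $\gv:H_3(X_r)\to\R,$
compatible with the natural maps $X_\infty\to X_{r+1}\to X_r.$

Let $G_r$ be the group of compactly supported $C^r$ diffeomorphisms
of $\R.$
If $K$ is a finite complex, a homomorphism $\pi_1(K)\to G_r$ gives
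a Haefliger structure on $K\times\R$ which is the product structure
outside a compact set.
Its classifying map has as adjoint a map $K\to\Omega X_r,$ and
this construction yields a map $BG_r\to\Omega X_r.$

We shall use the following published results.

\begin{theorem}\label{T.known}
\textup{(i) (Thurston \cite{Th72})}~
$\gv:H_3(X_\infty)\to\R$ is surjective.
\vspace{.2em}

\textup{(ii) (Mather \cite{Ma74})}~
For $3\leq r<\infty,$ the group $G_r$ is perfect.
\vspace{.2em}

\textup{(iii) (Haefliger \cite{Haefliger}, Mather \cite{Ma73},
\cite{Ma75}; see also \cite{Th74})}~
The space $X_r$ is simply connected, and $BG_r\to\Omega X_r$ induces
an isomorphism on homology.
\end{theorem}

Composing this isomorphism with the homology suspension, we get
homomorphisms
\begin{equation}\label{d.sigma}
\sigma:\ H_2(G_r)\ \to\ H_3(X_r),
\end{equation}
which commute with the maps induced by $G_{r+1}\subseteq G_r$ and
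$X_{r+1}\to X_r.$

These have a concrete description.
Every $z\in H_2(G_r)$ is represented by a homomorphism
$\pi_1(\Sigma)\to G_r$ with $\Sigma$ a closed oriented surface,
in other words, by a relation $\prod_i\,[a_i,b_i]=1$ in $G_r.$
(Here $[a,b]=aba^{-1}b^{-1}.)$
Closing up a large interval to a circle, we get a foliation of
$\Sigma\times S^1$ transverse to the circles.
Its class, for a suitable orientation, is $\sigma(z).$

\begin{lemma}\label{L.sigma}
The map $\sigma$ is surjective.
Its kernel is generated by the classes of the relations $[f,h]=1,$
where $f$ is supported in $(-\infty,0)$ and $h$ in $(0,\infty).$
\end{lemma}

\begin{proof}
Put $X=X_r,$ and consider the homology spectral sequence of its path
fibration.
Since $X$ is simply connected, $E^2_{1,1}=0.$
Hence $d^3$ is an isomorphism from $H_3(X)$ to
$H_2(\Omega X)/d^2(E^2_{2,1}),$ and its inverse is induced by
the suspension.
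Also, $d^2$ identifies $H_2(X)$ with $H_1(\Omega X).$
The differentials commute with the action of $H_*(\Omega X),$ so
$d^2$ carries $E^2_{2,1}=H_2(X)\otimes H_1(\Omega X)$ onto the subgroup
generated by Pontryagin products of pairs of elements of
$H_1(\Omega X)=H_1(G_r).$

After conjugation, any two elements of $H_1(G_r)$ are represented by
$f$ and $h$ as in the statement.
The structure these define on $S^1\times S^1\times\R$ is pulled back
from that of $f$ over the negative half-line, and from that of $h$ over
the positive half-line.
So the corresponding map $S^1\times S^1\to\Omega X$ is given by
concatenation of loops, and represents the Pontryagin product.
\end{proof}

(For $r\geq 3$ the kernel is zero, by Theorem~\ref{T.known}(ii).
We need its description in order to include $r=2.)$

The compactness property we shall use is Kolmogorov's quantitative form
of the Arzel\`a--Ascoli theorem.
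Let $\|f\|_j$ denote the largest of the supremum norms of
$f,f',\dots,f^{(j)}.$

\begin{lemma}[cf.\ \cite{KT}]\label{L.entropy}
Given integers $j\geq 0$ and $M\geq 1,$ there is a constant $C$ with
the following property.
For every real $\mu\geq 1,$ the set of $C^j$ functions $f$ that vanish
outside $[-M,M]$ and satisfy $\|f\|_j\leq M$ can be partitioned into
at most $e^{C\mu}$ subsets, each of diameter at most $C\mu^{-j}$
under $\|\ \|_0.$
\end{lemma}

\begin{proof}
For $j=0,$ one subset will do.
For $j\geq 1,$ classify $f$ by the integer sequence
$n_i=\lfloor\mu^j f(i/\mu)\rfloor$ $(i\in\Z).$
This sequence vanishes for $|i|>M\mu,$ so it is determined by its
$j$-th differences.
Those are integers of absolute value at most $M+2^j,$ and they vanish
outside a fixed set of at most $2M\mu+j+1$ indices.
This gives the bound on the number of classes.

If $h$ is the difference of two functions in one class, then
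$|h|\leq\mu^{-j}$ at the points $i/\mu,$ and $|h^{(j)}|\leq 2M$
everywhere.
Near any real number, interpolate $h$ by a polynomial of degree $<j$ at
$j$ consecutive points $i/\mu.$
Both the polynomial and the Lagrange remainder are at most a constant
times $\mu^{-j}$ there, which bounds the diameter.
\end{proof}

\section{Finite expressions and their shapes}\label{S.shapes}

Fix an integer $r\geq 2.$
Let $E$ be the space of compactly supported $C^{r-1}$ functions
$\R\to\R,$ regarded as a vector space over $\Q,$ and let
$\Lambda=\bigwedge^2_{\Q}E$ be its algebraic exterior square.

\begin{definition}\label{D.R}
We denote by $R$ the $\Q$-subspace of $\Lambda$ spanned by the
elements of the following three sorts.
\vspace{.2em}

\textup{(a)}~ $(x\circ g)\wedge(y\circ g)-x\wedge y,$ where $x,y\in E$
and $g\in G_r.$
\vspace{.2em}

\textup{(b)}~ $s\wedge w,$ where $s,w\in E$ and $s$ is of class $C^r.$
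\vspace{.2em}

\textup{(c)}~ $p\wedge q,$ where $p\in E$ is supported in $(-\infty,0]$
and $q\in E$ in $[0,\infty).$
\end{definition}

Our new invariant will take values in $\Lambda/R.$
To show that this space is large, we use the alternating form
\begin{equation}\label{d.area}
\langle x,y\rangle\ =\ \textstyle\int_\R x\,y'\qquad(x,y\in E).
\end{equation}
It is unchanged when both arguments are composed with the same
$g\in G_r,$ and it vanishes on the pairs in~(c).
Also,
\begin{equation}\label{d.bound}
|\langle x,y\rangle|\ =\ |\langle y,x\rangle|\ \leq\
\|x\|_0\ \textstyle\int_\R|y'|.
\end{equation}

The form does not vanish on the pairs in~(b), so it does not descend
to $\Lambda/R.$
We shall apply it instead to the {\em difference} of two expressions.

Fix $u_0,v_0\in E,$ and suppose that $u,v\in E$ satisfy
$u\wedge v\equiv u_0\wedge v_0\pmod R.$
Absorbing rational coefficients into the functions, and adding zero
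terms if necessary, we can write
\begin{equation}\label{d.expr}
u\wedge v\ =\ u_0\wedge v_0\,+\,\sum_{j=1}^n
\big((x_j\circ g_j)\wedge(y_j\circ g_j)-x_j\wedge y_j
+s_j\wedge w_j+p_j\wedge q_j\big),
\end{equation}
with terms as in Definition~\ref{D.R}.
List the functions that appear as factors in~(\ref{d.expr}), from
left to right, as $f_1,\dots,f_m,$ where $m=8n+4.$
Thus $f_1=u,$ $f_2=v,$ $f_5=x_1\circ g_1,$ and so on.

\begin{definition}\label{D.shape}
We shall say that the expression~\textup{(\ref{d.expr})} has
{\em shape} $(n,L,M)$ if
\vspace{.2em}

\textup{(i)}~ $L\subseteq\Q^m$ is the space of all rational linear
relations among $f_1,\dots,f_m,$ and
\vspace{.2em}

\textup{(ii)}~ $M$ is a positive integer such that all the $f_i$ and
$g_j-\id$ vanish outside $[-M,M],$ and all the norms
$\|f_i\|_{r-1},$ $\|s_j\|_r,$ $\|g_j-\id\|_r$ are at most $M.$
\end{definition}

Every expression has a shape, and there are only countably many shapes.
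(This is why we work over $\Q.)$

Suppose we have two expressions of the same shape.
Mark the entries of the second with bars, and write
$\Delta f_i=f_i-\bar f_i.$
In particular, put
\[
\xi_j\ =\ x_j\circ g_j-\bar x_j\circ\bar g_j,\qquad
\eta_j\ =\ y_j\circ g_j-\bar y_j\circ\bar g_j;
\]
these are among the $\Delta f_i.$

\begin{lemma}\label{L.difference}
In this situation,
\begin{equation}\label{d.difference}
\langle\Delta u,\Delta v\rangle\ =\ \sum_{j=1}^n
\big(\langle\xi_j,\eta_j\rangle-\langle\Delta x_j,\Delta y_j\rangle
+\langle\Delta s_j,\Delta w_j\rangle\big).
\end{equation}
\end{lemma}

\begin{proof}
Every rational linear relation among the $f_i$ holds among the
$\bar f_i,$ and hence among the $\Delta f_i.$
So there is a $\Q$-linear map $T:E\to E$ with $Tf_i=\Delta f_i$ for
all $i.$
Apply to~(\ref{d.expr}) the $\Q$-linear map $\Lambda\to\R$ taking
$x\wedge y$ to $\langle Tx,Ty\rangle.$
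The term $u_0\wedge v_0$ contributes nothing, since $\Delta u_0=0.$
Neither does $p_j\wedge q_j,$ since $\Delta p_j$ and $\Delta q_j$
are supported in opposite half-lines.
What remains is~(\ref{d.difference}).
\end{proof}

To see where we are going, consider the easy case in which
$g_j=\bar g_j$ and $s_j=\bar s_j$ for all $j.$
Then $\xi_j=\Delta x_j\circ g_j$ and $\eta_j=\Delta y_j\circ g_j,$
so~(\ref{d.difference}) says that $\langle\Delta u,\Delta v\rangle=0.$
In general we cannot make the $g_j$ and $s_j$ agree exactly.
But they are of class $C^r,$ so we can make them agree very closely
by dividing the expressions into a moderate number of classes.

\begin{proposition}\label{P.cover}
Fix $u_0,v_0$ and a shape, and let $P$ be the set of pairs $(u,v)$ that
have an expression~\textup{(\ref{d.expr})} of that shape.
Then there is a constant $C>0$ such that for every $\mu\geq 1,$ the set
$P$ is a union of at most $e^{C\mu}$ subsets, within each of which any
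two pairs satisfy
\begin{equation}\label{d.small}
|\langle u-\bar u,\ v-\bar v\rangle|\ \leq\ C\,\mu^{2-2r}.
\end{equation}
\end{proposition}

\begin{proof}
Choose one expression of the given shape for each pair in $P.$
Below, implied constants depend only on $r$ and the shape.

Apply Lemma~\ref{L.entropy} with exponent $r$ to each of the functions
$g_j-\id$ and $s_j,$ and with exponent $r-2$ to each of the derivatives
$f_i'.$
The common refinement of these finitely many partitions divides $P$
into $e^{O(\mu)}$ subsets.
For two members of the same subset, we have for all $i$ and $j$
\begin{equation}\label{d.close}
\|g_j-\bar g_j\|_0=O(\mu^{-r}),\quad
\|\Delta s_j\|_0=O(\mu^{-r}),\quad
\textstyle\int|(\Delta f_i)'|=O(\mu^{2-r}).
\end{equation}

We now estimate one summand of~(\ref{d.difference}), dropping the
subscript $j.$
By~(\ref{d.bound}) and~(\ref{d.close}),
$\langle\Delta s,\Delta w\rangle=O(\mu^{2-2r}).$

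For the other two terms, let $\xi^*=\Delta x\circ g$ and
$\eta^*=\Delta y\circ g.$
By invariance of the form,
\begin{equation}\label{d.telescope}
\langle\xi,\eta\rangle-\langle\Delta x,\Delta y\rangle\ =\
\langle\xi,\eta\rangle-\langle\xi^*,\eta^*\rangle\ =\
\langle\xi-\xi^*,\,\eta\rangle+\langle\xi^*,\,\eta-\eta^*\rangle.
\end{equation}
Here $\xi-\xi^*=\bar x\circ g-\bar x\circ\bar g.$
Since $r\geq 2,$ we have $|\bar x'|\leq M,$ and so
$\|\xi-\xi^*\|_0=O(\mu^{-r}).$
In the same way, $\|\eta-\eta^*\|_0=O(\mu^{-r}).$
On the other hand, $\int|\eta'|$ and
$\int|(\xi^*)'|=\int|(\Delta x)'|$ are $O(\mu^{2-r})$
by~(\ref{d.close}).
So by~(\ref{d.bound}), the right-hand side of~(\ref{d.telescope}) is
$O(\mu^{2-2r}).$
Summing over $j$ gives~(\ref{d.small}).
\end{proof}

\section{A family of diagonal sums}\label{S.diag}

For $g\in G_r$ let $\ell(g)=\log g'\in E.$
Writing $gh$ for $g\circ h,$ we have by the chain rule
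\begin{equation}\label{d.chain}
\ell(gh)\ =\ \ell(g)\circ h+\ell(h).
\end{equation}
Note that $g\in G_{r+1}$ if and only if $\ell(g)$ is of class $C^r.$

Choose $C^\infty$ functions $\varphi,\psi$ with compact support in
$(0,1)$ such that $\langle\varphi',\psi'\rangle=1.$
(Since $\langle\varphi',\psi'\rangle=\int\varphi'''\psi,$ we may take
any nonzero $\varphi,$ and for $\psi$ a multiple of $\varphi'''.)$
For small $t>0,$ the maps $A_t=\id+t\varphi$ and $B_t=\id+t\psi$ are
smooth diffeomorphisms with derivatives at least $1/2.$
In each norm $\|\ \|_j$ we have $\ell(A_t)=t\varphi'+O(t^2)$ and
$\ell(B_t)=t\psi'+O(t^2),$ and
\begin{equation}\label{d.t2}
\ell(A_t)\circ B_t-\ell(A_t)\ =\ O(t^2),\qquad
\ell(B_t)\circ A_t-\ell(B_t)\ =\ O(t^2).
\end{equation}
Moreover, for small $t,$
\begin{equation}\label{d.positive}
\langle\ell(A_t),\,\ell(B_t)\rangle\ \geq\ t^2/2.
\end{equation}

We shall place small copies of these diffeomorphisms side by side.
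Put
\begin{equation}\label{d.params}
N_k=8^{rk},\qquad \delta_k=2^{-k}/N_k,\qquad
t_k=2^{-k}\,\delta_k^{\,r-1}=2^{-rk}N_k^{1-r}.
\end{equation}
We consider only $k\geq k_0,$ where $k_0\geq 1$ is so large that the
statements above hold for all $t=t_k.$
Divide $[2^{-k},2^{1-k}]$ into $N_k$ intervals of length $\delta_k.$
Let $\J_k$ be the set of these intervals, and let $\J=\bigcup_k\J_k.$
For $J\in\J_k,$ let $a_J$ and $b_J$ be the conjugates of $A_{t_k}$ and
$B_{t_k}$ by the increasing affine map taking $[0,1]$ to $J.$
They are supported in the interior of $J.$

Give $\{0,1\}^\J$ the measure under which the coordinates are
independent fair coin tosses.
For $\omega\in\{0,1\}^\J,$ let $a_\omega$ agree with $a_J$ on each $J$
such that $\omega_J=1,$ and with the identity everywhere else.
Define $b_\omega$ in the same way from the $b_J.$

\begin{lemma}\label{L.smooth}
The maps $a_\omega$ and $b_\omega$ lie in $G_r.$
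If we put $u_\omega=\ell(a_\omega)$ and $v_\omega=\ell(b_\omega),$ then
\begin{equation}\label{d.smoother}
u_\omega\circ b_\omega-u_\omega\quad\text{and}\quad
v_\omega\circ a_\omega-v_\omega\quad\text{are of class }C^r,
\end{equation}
and $[a_\omega,b_\omega]\in G_{r+1}.$
\end{lemma}

\begin{proof}
A series of smooth functions with disjoint supports converges under
$\|\ \|_r$ as soon as the norms of its terms tend to $0.$
For $J\in\J_k,$
\[
\|a_J-\id\|_r\ =\ O(t_k\,\delta_k^{1-r})\ =\ O(2^{-k}).
\]
So $a_\omega$ is $C^r.$
Its derivative is at least $1/2,$ so it lies in $G_r.$
The same applies to $b_\omega.$

Next, $u_\omega\circ b_\omega-u_\omega$ is the sum of the functions
$\ell(a_J)\circ b_J-\ell(a_J)$ over those $J$ with $\omega_J=1.$
By~(\ref{d.t2}), the term indexed by $J\in\J_k$ has $C^r$ norm
\[
O(t_k^2\,\delta_k^{-r})\ =\ O(4^{-k}\,\delta_k^{\,r-2}),
\]
which tends to $0$ because $r\geq 2.$
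This and the symmetric argument give~(\ref{d.smoother}).

Finally, drop the subscript $\omega,$ and let $c=[a,b],$ so that
$ab=c\,(ba).$
By~(\ref{d.chain}),
\[
\ell(c)\circ(ba)\ =\ \ell(ab)-\ell(ba)\ =\ (u\circ b-u)-(v\circ a-v).
\]
The right-hand side is $C^r,$ and so is $(ba)^{-1}.$
Hence $\ell(c)$ is $C^r,$ and $c\in G_{r+1}.$
\end{proof}

Observe that $u_\omega$ and $v_\omega$ are switched on and off in the
{\em same} intervals.
This makes the form~(\ref{d.area}) positive on their differences, which
is what we shall play against Proposition~\ref{P.cover}.

\begin{proposition}\label{P.null}
Every fiber of the map $\{0,1\}^\J\to\Lambda/R$ taking $\omega$ to
$u_\omega\wedge v_\omega+R$ has measure zero.
Hence this map has uncountable image.
\end{proposition}

\begin{proof}
Let $d_k(\omega,\bar\omega)$ be the number of $J\in\J_k$ such that
$\omega_J\neq\bar\omega_J.$
The intervals $J$ have disjoint interiors, and~(\ref{d.area}) is
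unchanged by increasing affine substitutions.
So by~(\ref{d.positive}), for every $k,$
\begin{equation}\label{d.large}
\begin{split}
\langle u_\omega-u_{\bar\omega},\ v_\omega-v_{\bar\omega}\rangle
\ &=\ \sum_{J\in\J}(\omega_J-\bar\omega_J)^2\,
\langle\ell(a_J),\ell(b_J)\rangle\\
&\geq\ \tfrac12\,t_k^2\ d_k(\omega,\bar\omega).
\end{split}
\end{equation}

Given a nonempty fiber, let $(u_0,v_0)$ be the pair attached to one of
its points.
For every $\omega$ in the fiber, $(u_\omega,v_\omega)$ has an
expression~(\ref{d.expr}).
There are countably many shapes, so it suffices to fix one, and to show
that the set $S$ of those $\omega$ having an expression of that shape
is null.

Take $C$ as in Proposition~\ref{P.cover}, and for large $k,$ apply that
proposition with $\mu=N_k/(16\,C).$
We find that $S$ is a union of at most $e^{N_k/16}$ subsets, on each of
which, by~(\ref{d.small}), (\ref{d.large}) and~(\ref{d.params}),
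\[
d_k(\omega,\bar\omega)\ \leq\ 2\,C\,\mu^{2-2r}\,t_k^{-2}\ =\
2\,C\,(16\,C)^{2r-2}\ 4^{rk}.
\]
Since $N_k=8^{rk},$ this is at most $N_k/4$ when $k$ is large.

Now for fixed $\bar\omega,$ the number $d_k(\omega,\bar\omega)$ is
distributed as the number of heads in $N_k$ tosses.
By Hoeffding's inequality, the probability that it is at most $N_k/4$
does not exceed $e^{-N_k/8}.$
So $S$ has outer measure at most $e^{N_k/16}\,e^{-N_k/8}$ for all large
$k,$ and is therefore null.
\end{proof}

\section{The main theorem}\label{S.main}

By the {\em rank} of an abelian group $H$ we mean the dimension of
$H\otimes\Q.$

\begin{theorem}\label{T.main}
Let $r\geq 2$ be an integer.
Then
\vspace{.2em}

\textup{(i)}~ There is a homomorphism $\Theta$ from $H_3(X_r)$ to a
rational vector space, which vanishes on the image of $H_3(X_{r+1})$
and has uncountable image.
Consequently,
\vspace{.2em}

\textup{(ii)}~ The cokernel of $H_3(X_{r+1})\to H_3(X_r)$ has
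uncountable rank, and
\vspace{.2em}

\textup{(iii)}~ The kernel of $\gv:H_3(X_r)\to\R$ has uncountable rank.
\end{theorem}

\begin{proof}
(i): For $g,h\in G_r,$ define
\begin{equation}\label{d.theta}
\theta(g,h)\ =\ (\ell(g)\circ h)\wedge\ell(h)+R\ \in\ \Lambda/R.
\end{equation}
This is a $2$-cocycle with trivial action.
Indeed, given $f,g,h\in G_r,$ put $x=\ell(f)\circ(gh),$
$y=\ell(g)\circ h$ and $w=\ell(h).$
By~(\ref{d.chain}) and Definition~\ref{D.R}(a), we have modulo $R$
\[
\theta(f,g)+\theta(fg,h)\,=\,x\wedge y+(x+y)\wedge w\,=\,
y\wedge w+x\wedge(y+w)\,=\,\theta(g,h)+\theta(f,gh).
\]

Thus $\theta$ induces a homomorphism $\theta_*:H_2(G_r)\to\Lambda/R.$
It also defines a central extension of $G_r$ by $\Lambda/R,$ in which
the elements $g$ have lifts $\tilde g$ satisfying
$\tilde g\,\tilde h=\theta(g,h)\,\widetilde{gh}.$
With a suitable orientation convention, the value of $\theta_*$ on the
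class of a relation $\prod_i\,[a_i,b_i]=1$ is the central element
$\prod_i\,[\tilde a_i,\tilde b_i].$

By Definition~\ref{D.R}(b),
\begin{equation}\label{d.vanish}
\theta(g,h)=0\quad\text{whenever $g$ or $h$ lies in $G_{r+1}.$}
\end{equation}
So $\theta_*$ vanishes on the image of $H_2(G_{r+1}).$
If $f$ and $h$ are as in Lemma~\ref{L.sigma}, then
$\theta(f,h)=\theta(h,f)=0$ by Definition~\ref{D.R}(c), so $\tilde f$
and $\tilde h$ commute.
Hence by that lemma, $\theta_*=\Theta\circ\sigma$ for a unique
homomorphism $\Theta:H_3(X_r)\to\Lambda/R.$
Since $\sigma$ is also surjective with $r+1$ in place of $r,$ the map
$\Theta$ vanishes on the image of $H_3(X_{r+1}).$

It remains to find uncountably many values of $\theta_*.$
Take $\omega\in\{0,1\}^\J,$ and write $a=a_\omega,$ $b=b_\omega$ and
$c=[a,b].$
By Lemma~\ref{L.smooth}, $c\in G_{r+1}.$
As $r+1\geq 3,$ Theorem~\ref{T.known}(ii) lets us write
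$c^{-1}=\prod_i\,[c_i,d_i]$ with all $c_i,d_i\in G_{r+1}.$
Let $z_\omega\in H_2(G_r)$ be the class of the relation
\[
[a,b]\ \textstyle\prod_i\,[c_i,d_i]\ =\ 1.
\]

By~(\ref{d.vanish}), the map $g\mapsto\tilde g$ is a homomorphism on
$G_{r+1},$ so $\prod_i\,[\tilde c_i,\tilde d_i]=\tilde c^{\,-1}.$
Again by~(\ref{d.vanish}), $\widetilde{ab}=\tilde c\ \widetilde{ba},$
whence
$[\tilde a,\tilde b]=(\theta(a,b)-\theta(b,a))\,\tilde c.$
Therefore, using~(\ref{d.smoother}) and Definition~\ref{D.R}(b) at the
last step,
\[
\theta_*(z_\omega)\ =\
(u_\omega\circ b)\wedge v_\omega-(v_\omega\circ a)\wedge u_\omega+R
\ =\ 2\,u_\omega\wedge v_\omega+R.
\]
By Proposition~\ref{P.null}, this takes uncountably many values.

(ii): The cokernel maps onto the image of $\Theta.$
That image is an uncountable subgroup of a rational vector space, so it
has uncountable rank.

(iii): Let $\zeta\in H_3(X_r).$
By Theorem~\ref{T.known}(i), there is a class $\zeta'$ coming from
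$H_3(X_\infty)$ with $\gv(\zeta')=\gv(\zeta).$
Then $\zeta-\zeta'\in\ker\gv,$ and by~(i),
$\Theta(\zeta-\zeta')=\Theta(\zeta).$
So $\ker\gv$ also maps onto the image of $\Theta.$
\end{proof}

{\em Remark:}
If $\omega$ has only finitely many nonzero coordinates, then $a_\omega$
and $b_\omega$ are smooth, and $\theta_*(z_\omega)=0.$
Every pair $(a_\omega,b_\omega)$ is a $C^r$ limit of such pairs.
So our invariant is discontinuous in the same way as the homomorphism
of \cite[\S6]{Bergman}: it kills the finite diagonal sums, but not all
of their limits.

Let us restate the theorem in terms of foliations.

\begin{corollary}\label{C.foliations}
For every integer $r\geq 2$ there are a closed oriented surface $\Sigma$
and an uncountable family of $C^r$ foliations of $\Sigma\times S^1,$
transverse to the circles and having Godbillon--Vey number zero, such
that no nontrivial finite integer combination of them is $C^r$ cobordant
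to a $C^{r+1}$ foliation.
In particular, none of them bounds, and no two are cobordant.
\end{corollary}

\begin{proof}
By the proof of Theorem~\ref{T.main}(iii), there are uncountably many
classes in $\ker\gv$ whose images under $\Theta$ are linearly
independent.
By Lemma~\ref{L.sigma} and the description of $\sigma$ preceding it,
each is represented by a foliation of some $\Sigma\times S^1$ transverse
to the circles.
Some one genus occurs for uncountably many of them.
\end{proof}

\begin{corollary}\label{C.homotopy}
For every integer $r\geq 2,$ neither $X_{r+1}\to X_r$ nor
$X_\infty\to X_r$ is a weak homotopy equivalence, and the kernel of
$\gv:\pi_3(X_r)\to\R$ has uncountable rank.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{T.main}(ii).
The second follows from Theorem~\ref{T.main}(iii), since the Hurewicz
map $\pi_3\to H_3$ of a simply connected space is surjective.
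\end{proof}

\section{A cautionary example}\label{S.example}

One might think that $\Lambda/R$ is bound to be large, simply because
an algebraic exterior square is so large, and that the
form~(\ref{d.area}) is only a convenience.
But for merely continuous functions, where that form is not available,
the corresponding space is zero.
The proof is an infinite repetition of the kind familiar from the work
of Mather and Tsuboi in low regularity (cf.\ \cite{Ts89}).

\begin{example}\label{E.continuous}
Let $E_0$ be the space of compactly supported continuous functions
on $\R.$
Then $\bigwedge^2_{\Q}E_0$ is spanned by the elements of the
sorts~\textup{(a)} and~\textup{(c)} of Definition~\ref{D.R}, formed from
functions in $E_0$ and diffeomorphisms in $G_\infty.$
\end{example}

\begin{proof}
Work modulo these elements.
On a bounded interval, any increasing affine map agrees with a member
of $G_\infty.$
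Hence $p\wedge q\equiv 0$ whenever some point has the support of $p$
on one side and that of $q$ on the other.
Also, it suffices to show that $u\wedge v\equiv 0$ when $u$ and $v$ are
supported in $[0,1].$

For $i=1,\dots,4,$ let $h_i$ be the increasing affine map taking
$[i,i+1]$ to $[0,5].$
The operator $U\mapsto\frac12\sum_i U\circ h_i$ halves the supremum
norm of continuous functions supported in $[0,5].$
So there are such functions $U$ and $V$ with
\[
U\ =\ u+\textstyle\frac12\sum_i U\circ h_i,\qquad
V\ =\ v+\textstyle\frac12\sum_i V\circ h_i.
\]
Expanding, and discarding the cross terms, we get
$U\wedge V\equiv u\wedge v+4\cdot\frac14\,U\wedge V.$
Thus $u\wedge v\equiv 0.$
\end{proof}

\section{Some questions}\label{S.qs}

The proof of Proposition~\ref{P.null} compares the size of the diagonal
sums with the bound $\mu^{2-2r}$ of~(\ref{d.small}), and it wins by at
most one power of $N_k.$
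So it needs the diffeomorphisms in~(\ref{d.expr}) to be about as smooth
as $a_\omega$ and $b_\omega.$
In class $C^\infty,$ our $t_k$ would have to decrease faster than every
power of $\delta_k,$ and the comparison would give nothing.
Thus the following case of~(\ref{d.problem}) remains open.

\begin{question}\label{Q.smooth}
Is $\gv:H_3(X_\infty)\to\R$ injective?
\end{question}

For the same reason, I do not know whether our foliations would bound
if the cobordism were allowed one derivative fewer.

\begin{question}\label{Q.loss}
For $r\geq 3,$ does the map $H_3(X_r)\to H_3(X_{r-1})$ annihilate the
kernel of $\gv$?
\end{question}

Finally, a conjecture of Haefliger and Thurston (see \cite{Th74})
predicts that the space $B\overline{\Gamma}{}^{\,r}_n$ of codimension
$n$ is $2n$-connected.
For $n\geq 2,$ this would force the second homology of the identity
component of the group of compactly supported $C^r$ diffeomorphisms of
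$\R^n$ to come from the topology of that group, and hence to be
countable.
The cocycle~(\ref{d.theta}) makes sense for that group, with $\ell(g)$
the logarithm of the Jacobian.
What is missing is an invariant bilinear form to take the place
of~(\ref{d.area}).

\begin{question}\label{Q.higher}
For $n\geq 2$ and large finite $r,$ does the analog of $\theta_*$ for
diffeomorphisms of $\R^n$ have uncountable image?
\end{question}

\begin{thebibliography}{00}

\bibitem{Bergman} G.\,M.\,Bergman,
{\em Continuity of homomorphisms on pro-nilpotent algebras,}
arXiv preprint, July 2010.

\bibitem{Bott} R.\,Bott,
{\em On some formulas for the characteristic classes of group-actions,}
in Lecture Notes in Math.\ {\bf 652}, Springer, 1978, 25--61.

\bibitem{CC} J.\,Cantwell and L.\,Conlon,
{\em Smoothability of proper foliations,}
Ann.\ Inst.\ Fourier {\bf 38} (1988), no.\,3, 219--244.

\bibitem{Ghys} \'E.\,Ghys,
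{\em L'invariant de Godbillon--Vey,}
S\'eminaire Bourbaki, exp.\ 706,
Ast\'erisque {\bf 177--178} (1989), 155--181.

\bibitem{GV} C.\,Godbillon and J.\,Vey,
{\em Un invariant des feuilletages de codimension $1,$}
C.\,R.\ Acad.\ Sci.\ Paris S\'er.\ A {\bf 273} (1971), 92--95.

\bibitem{Greenberg} P.\,Greenberg,
{\em Classifying spaces for foliations with isolated singularities,}
Trans.\ Amer.\ Math.\ Soc.\ {\bf 304} (1987), 417--429.

\bibitem{Haefliger} A.\,Haefliger,
{\em Homotopy and integrability,}
in Manifolds -- Amsterdam 1970,
Lecture Notes in Math.\ {\bf 197}, Springer, 1971, 133--163.

\bibitem{IM} S.\,O.\,Ivanov and R.\,Mikhailov,
{\em On discrete homology of a free pro-$p$-group,}
Compos.\ Math.\ {\bf 154} (2018), 2195--2204.

\bibitem{KT} A.\,N.\,Kolmogorov and V.\,M.\,Tikhomirov,
{\em $\varepsilon$-entropy and $\varepsilon$-capacity of sets in
function spaces,}
Uspekhi Mat.\ Nauk {\bf 14} (1959), no.\,2, 3--86.

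\bibitem{Ma73} J.\,N.\,Mather,
{\em Integrability in codimension $1,$}
Comment.\ Math.\ Helv.\ {\bf 48} (1973), 195--233.

\bibitem{Ma74} J.\,N.\,Mather,
{\em Commutators of diffeomorphisms,}
Comment.\ Math.\ Helv.\ {\bf 49} (1974), 512--528.

\bibitem{Ma75} J.\,N.\,Mather,
{\em Loops and foliations,}
in Manifolds -- Tokyo 1973, Univ.\ Tokyo Press, 1975, 175--180.

\bibitem{Morita} S.\,Morita,
{\em Discontinuous invariants of foliations,}
in Foliations (Tokyo, 1983),
Adv.\ Stud.\ Pure Math.\ {\bf 5}, 1985, 169--193.

\bibitem{Th72} W.\,Thurston,
{\em Noncobordant foliations of $S^3,$}
Bull.\ Amer.\ Math.\ Soc.\ {\bf 78} (1972), 511--514.

\bibitem{Th74} W.\,Thurston,
{\em Foliations and groups of diffeomorphisms,}
Bull.\ Amer.\ Math.\ Soc.\ {\bf 80} (1974), 304--307.

\bibitem{Ts89} T.\,Tsuboi,
{\em On the foliated products of class $C^1,$}
Ann.\ of Math.\ (2) {\bf 130} (1989), 227--271.

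\bibitem{Ts95} T.\,Tsuboi,
{\em A characterization of the Godbillon--Vey invariant,}
Sugaku Expositions {\bf 8} (1995), 165--182.

\bibitem{VH} A.\,G.\,Vitushkin and G.\,M.\,Henkin,
{\em Linear superpositions of functions,}
Russian Math.\ Surveys {\bf 22} (1967), no.\,1, 77--125.

\end{thebibliography}

\end{document}
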